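# Branches of the planar minimal spanning tree: Absolute continuity under conformal maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** The scaling limit of the planar minimal spanning tree is invariant under similarities, and simulations indicate that it is not invariant under other conformal maps. Such a map rescales the near-critical labels that define the tree by a factor varying in space. A rescaling of the labels is already singular for a single near-critical percolation interface. We prove that it is not singular for the branches of the tree: the law of the subtree spanned by finitely many points is mutually absolutely continuous with respect to its image under any conformal map. The proof bounds a second difference of the log-likelihood, in which the bulk contribution cancels site by site. What remains is carried by near ties between labels on a set of dimension smaller than two.

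## 1. Introduction

### 1.1. Background and motivation

Give the edges of a planar lattice random weights and consider the spanning tree of least weight. Aizenman, Burchard, Newman and Wilson [ABNW99] constructed subsequential scaling limits of this minimal spanning tree. For a version on the triangular lattice, Garban, Pete and Schramm [GPS18b] proved that the limit $\mathsf{MST}_\infty$ exists and is invariant under translations, rotations and dilations.

Its behavior under other conformal maps is less clear. Wilson [Wil04] observed numerically that the law of the subtree joining three points is not conformally invariant, and non-invariance is conjectured in [GPS18b, Conj. 8.1]. On the other hand, watersheds, which are branches of the dual tree, pass several numerical tests for being SLE curves [DASRH12].

The reason to expect a change of law is explained in [GPS10]. The tree depends on the order of the labels in near-critical percolation, and a conformal map $\varphi$ multiplies these labels by $|\varphi'|^{3/4}$ [GPS18a]. For percolation itself, such a change is drastic. Nolin and Werner [NW09] showed that a single near-critical interface is singular with respect to the critical one.

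The alternative between singularity and absolute continuity was raised for near-critical curves by Makarov and Smirnov [MS10]. For the FK-Ising model, a thermal perturbation of the whole configuration is singular [GK25]. Feng [Fen26] recently proved that the same perturbation of a single spin interface is absolutely continuous, because a logarithmically divergent bulk term cancels. We ask the corresponding question for the tree:

> Is the conformal image of a branch of $\mathsf{MST}_\infty$ singular with respect to a branch, or absolutely continuous?

This question comes out of the discussion in [GPS10, GPS18b], although it is not one of their numbered conjectures. We know of no earlier comparison between the two laws for a map that is not a similarity. We prove that they are equivalent for every conformal map and every finite subtree.

### 1.2. The model and its finite subtrees

Let $\omega$ be critical site percolation on the triangular lattice of mesh $\eta$. Put $r_\eta:=\eta^2/\alpha_4(\eta,1)$, where $\alpha_4$ is the critical alternating four-arm probability. A function $r:\mathbb C\to(0,\infty)$ is *admissible* if $\log r$ is bounded and Lipschitz.

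Under $\mathbb P^r$, each site $x$ carries an independent exponential *clock* $\tau_x$ of rate $r(x)r_\eta$. Its *label* is
$$\lambda_x:=-\tau_x\ \text{ if $x$ is open in }\omega,\qquad \lambda_x:=\tau_x\ \text{ if $x$ is closed in }\omega .$$
A site is *$\lambda$-open* if $\lambda_x\le\lambda$, and *$\lambda$-closed* otherwise.

The weight of an edge is the larger label of its two endpoints, and the endpoint carrying this label is its *later* endpoint. Ties are broken by a fixed ordering of the edges. The tree $T$ consists of the edges that are not the heaviest edge of any cycle.

For $r\equiv1$, this is the tree of [GPS18b], except that ties are broken there by the smaller label. The two rules have the same scaling limit. This is remarked in [GPS18b, §1.1], and it also follows from Proposition 3.4 below.

Fix distinct *marked points* $\mathbf z=(z_1,\dots,z_k)$ and, for each of them, a nearest site. A *branch* is the tree path between two of these marked sites, and $\mathcal T_\eta$ is the union of the branches. As $\eta\to0$, the compact set $\mathcal T_\eta$ converges in law for the Hausdorff distance (§3.2). We write $\nu^r_{\mathbf z}$ for the limit law. For $r\equiv1$ we write $\nu_{\mathbf z}$, which is the law of the subtree of $\mathsf{MST}_\infty$ spanned by $\mathbf z$.

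### 1.3. Conformal quasi-invariance of finite subtrees

**Theorem 1.1.** *Let $\varphi:D\to D'$ be a conformal map between simply connected domains of $\mathbb C$, and let $z_1,\dots,z_k\in D$.*

*(i) The image under $\varphi$ of the restriction of $\nu_{\mathbf z}$ to $\{\mathcal T\subset D\}$ is mutually absolutely continuous with respect to the restriction of $\nu_{\varphi(\mathbf z)}$ to $\{\mathcal T\subset D'\}$.*

*(ii) If $\varphi$ is a Möbius map whose pole is not a marked point, then $\varphi_*\nu_{\mathbf z}$ and $\nu_{\varphi(\mathbf z)}$ are mutually absolutely continuous.*

Thus the almost sure properties of finite subtrees are conformally invariant, whether or not their laws are. The theorem rests on an estimate that holds on the lattice, uniformly in the mesh.

**Theorem 1.2.** *Let $r$ and $r'$ be admissible. For every $\varepsilon>0$ there is $C<\infty$ such that, for all small $\eta$ and every set $\mathcal A$ of lattice trees,*
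$$\mathbb P^r(\mathcal T_\eta\in\mathcal A)\le\varepsilon+C\,\mathbb P^{r'}(\mathcal T_\eta\in\mathcal A)^{1/2}.$$
*Moreover, $\nu^r_{\mathbf z}$ and $\nu^{r'}_{\mathbf z}$ are mutually absolutely continuous.*

### 1.4. Organization of the paper and the cancellation mechanism

Section 2 collects the inputs. Section 3 proves an exact inequality and deduces both theorems from two statements, (E1) and (E2). These are proved in Sections 4 and 5. Appendix A contains a multipoint arm estimate used in both.

*The second difference.* The plan of the proof is taken from [Fen26]. The first derivative of the log-likelihood of a curve has no useful bound, so one estimates a second difference, where it drops out. One then shows that the bulk cancels locally and that the remainder is carried by a thin set.

Put $h:=\log(r'/r)$, and let $\mathbb P^\pm$ have rates $re^{\pm h}$. For an observation $Y$ that determines $\mathcal T_\eta$, we obtain
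$$\log\mathbb P^+(Y=y)+\log\mathbb P^-(Y=y)-2\log\mathbb P^r(Y=y)\ \ge\ -\,\mathbb E^r[Z\mid Y=y]. \tag{1.1}$$
In [Fen26], the left side is controlled by a lower bound on a conditional variance. Here we use a change of variables, adapted from the two-sided transformations of Pfister [Pfi81], Richthammer [Ric07], and Miłoś and Peled [MP15].

*The cancellation of the bulk.* Multiplying each clock by $e^{\mp h(x)}$ maps $\mathbb P^r$ to $\mathbb P^\pm$ exactly, but it may change the tree. We correct this map only where a comparison that matters for the tree is close to a tie. Every other site contributes zero to $Z$.

Heuristically, a box of side $\rho$ contains a bounded number of relevant comparisons at scale $\rho$, and $h$ varies by $O(\rho)$ across it. The box therefore costs $\rho^2$. For the whole tree, each dyadic scale would contribute a constant, and the sum would diverge logarithmically, as the specific heat does in [Fen26]. A finite subtree is determined by the labels on a set that meets only $\rho^{-2+\theta}$ such boxes, for some $\theta>0$, and the sum converges.

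*The two remaining statements* are:

- **(E1)** The cost $Z$ is bounded in probability, uniformly in $\eta$ (Proposition 3.3).
- **(E2)** The conformal image of a subtree is the subtree for the rate $|\varphi'|^{-3/4}$ (Proposition 3.4).

Statement (E2) is expected from [GPS10, GPS18b], and its proof is a variant of their approximation by finitely many pivotal sites. We include the proof because their theorem is stated for constant rates and similarities.

### 1.5. Outlook

Theorem 1.1 does not decide whether the density differs from $1$, and we obtain no moment bounds for it. The count above suggests that the conformal image of the whole tree is singular; we do not prove this. The triangular lattice is used through the four-arm exponent and the conformal covariance of near-critical percolation.

## 2. Preliminaries

We write $B(x,s)$ for the open disk, $B_R:=B(0,R)$, and $A(x;s,s'):=\{z:s\le|z-x|<s'\}$. Constants never depend on $\eta$.

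### 2.1. The tree

Almost surely, any finite set of sites is surrounded by a circuit in a finite open cluster of $\omega$. A path leaving the union of this cluster and its holes uses closed sites, so it can be rerouted through the cluster with smaller labels. Hence $T$ agrees on this union with its minimal spanning tree. In particular, $T$ is a spanning tree.

The following standard facts hold for both tie-breaking rules.

- **(T1)** If two sites are joined by a $\lambda$-open path, then the tree path between them is $\lambda$-open.
- **(T2)** A tree path contained in a subgraph is a path of the minimal spanning tree of that subgraph. It remains a tree path when labels outside it are increased.

For an edge $e\notin T$, let $C(e)$ be the cycle that $e$ forms with $T$. The later endpoint of $e$ has the largest label on $C(e)$.

### 2.2. Near-critical inputs

By [DGLZ22] and quasi-multiplicativity, $\alpha_4(s,s')\asymp(s/s')^{5/4}$. In particular, $r_\eta\asymp\eta^{3/4}$. The correlation length at level $\pm t$ is of order
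$$\xi(t):=\max(t^{-4/3},\eta).$$

Let $\lambda\le\lambda'$. A configuration is *intermediate* if its open sites include the $\lambda$-open sites and are included in the $\lambda'$-open sites. An annulus has *four $(\lambda,\lambda')$-arms* if, in some intermediate configuration, two distinct open clusters of the annulus cross it. It has *six $(\lambda,\lambda')$-arms* if, in some intermediate configuration, it has six disjoint monochromatic crossings, not all of the same color.

Theorems A and B are known for $r\equiv1$. They extend to admissible $r$ by monotonicity, since dividing the labels of that model by $r$ gives the law $\mathbb P^r$.

**Theorem A** (stability; [GPS18b, Prop. 1.3], [DSV09, Lemma 6.3], with the exponents of [SW01]). *If $|\lambda|,|\lambda'|\le M(s')^{-3/4}$, then $A(x;s,s')$ has four $(\lambda,\lambda')$-arms with probability at most $C_M(s/s')^{5/4}$. It has six with probability at most $C_M(s/s')^{5/2}$.*

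**Theorem B** ([Kes87]; see [Nol08]). *The Russo–Seymour–Welsh (RSW) bounds hold at the levels $\pm t$ on scales up to any fixed multiple of $\xi(t)$. The probability that a $(-t)$-open or $t$-closed path of diameter $d$ meets a given disk of radius $\xi(t)$ is at most $Ce^{-cd/\xi(t)}$.*

Splitting an annulus at the radius $\xi(|\lambda|)$ and applying both theorems gives, for all $\lambda$ and all $s<s'$,
$$\mathbb P^r\big(A(x;s,s')\text{ has four }(\lambda,\lambda)\text{-arms}\big)\le C(s/s')^{5/4}. \tag{2.1}$$

**Theorem C** (conformal covariance; [GPS18a, §10]). *In a bounded domain, for every continuous positive $r$, the process indexed by $\lambda$ of the $\lambda$-open configurations converges in law as $\eta\to0$, in the Skorokhod space over the quad-crossing space of [SS11]. Let $\varphi$ be conformal, with $|\varphi'|$ bounded away from $0$ and $\infty$. Then $\varphi$ maps the limit for the rate $1$ to the limit for the rate $r$ given by $r\circ\varphi=|\varphi'|^{-3/4}$.*

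### 2.3. A thin set containing the subtree

A site $x$ is *screened* if there is an open cluster of $\omega$, not containing $x$, such that the component of $x$ in its complement contains no marked site. Let $\mathcal S$ be the set of sites that are not screened. It contains the marked sites and depends only on $\omega$. Let $d(x)$ be the distance from $x$ to the marked points.

**Lemma 2.1.**

*(i) The tree path between two sites of $\mathcal S$ lies in $\mathcal S$.*

*(ii) The set $\mathcal S$ is almost surely finite, and $\mathbb P(\mathcal S\not\subset B_R)\to0$ as $R\to\infty$, uniformly in $\eta\le1$.*

*(iii) There is $\theta\in(0,1]$ with the following property. For $\ell\ge\eta$, the event that $\mathcal S$ meets $B(x,\ell)$ is contained in an event $N(x,\ell)$ that depends only on $\omega$ outside $B(x,\ell)$ and has probability at most $C(\ell/d(x))^\theta$.*

*Proof.* (i) If a cluster screens a site, it screens the whole component of that site in its complement. A tree path between unscreened sites that visited this component would leave the cluster and return to it. This contradicts (T1).

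(ii) Suppose that an open circuit surrounds the marked sites and that a closed circuit surrounds the open one. Then all sites outside the closed circuit are screened. By RSW, such circuits exist in $B_R$ with probability tending to $1$.

(iii) If $A(x;\ell,d(x)/2)$ contains a closed circuit surrounded by an open circuit, then the cluster of the latter screens $B(x,\ell)$. Let $N(x,\ell)$ be the complementary event and apply RSW. ∎

By (i) and (T2), the restriction of $T$ to $\mathcal S$ is the minimal spanning tree of $\mathcal S$, and it contains $\mathcal T_\eta$.

### 2.4. Essential sets

Fix $\lambda\le\lambda'$ and $\rho\ge\eta/4$. A finite set of sites $\Phi$ is *$\rho$-essential* if every annulus $A(x;s,s')$ that is disjoint from $\Phi$, with $x\in\Phi$, $s\ge\eta$ and $2s\le s'\le\rho$, has four $(\lambda,\lambda')$-arms. This event does not depend on the labels on $\Phi$.

**Lemma 2.2.** *Assume the four-arm bound $C_0(s/s')^{5/4}$ for $s'\le\rho$. There is $C$, depending only on $C_0$, such that the following hold.*

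*(i) For $\Phi=\{x_1,\dots,x_j\}$, put $d_1:=\rho$ and $d_i:=\min(\rho,\min_{l<i}|x_i-x_l|)$ for $i\ge2$. Then*
$$\mathbb P^r(\Phi\text{ is }\rho\text{-essential})\le C^j\prod_{i=1}^j(\eta/d_i)^{5/4}.$$

*(ii) Let $J$ be an interval that contains each label with probability at most $p$, and put $a:=p(\rho/\eta)^{3/4}$. The expected number of $\rho$-essential sets $\Phi\subset B(x,12\rho)$ that contain $x$, have $j$ elements and have all their labels in $J$ is at most*
$$Cp\,(\eta/\rho)^{5/4}\,\frac{(Ca)^{j-1}}{((j-1)!)^{3/8}} .$$

The proof is in Appendix A.

## 3. Proof of the theorems modulo two statements

### 3.1. The second-difference inequality

Fix admissible $r$ and $r'$, and put $h:=\log(r'/r)$. Let $H\ge1$ bound $|h|$ and the Lipschitz constant of $h$. Let $\mathbb P^\pm$ be the laws with rates $re^{\pm h}$. Write $\mathbb P:=\mathbb P^r$ and $u_x:=\log\tau_x$.

The observation $Y$ consists of the set $\mathcal S$, the colors of its sites in $\omega$, the later endpoint of each of its edges, and the restriction of $T$ to $\mathcal S$. It determines a graph $G$ on $\mathcal S$. Two sites *of the same color* are joined in $G$ if

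- they are lattice neighbors, or
- one is the later endpoint of an edge $e\notin T$ of $\mathcal S$ and the other lies on $C(e)$.

Suppose that the clocks on $\mathcal S$ are changed without changing their order across any edge of $G$. Then later endpoints are preserved, and each $e\notin T$ in $\mathcal S$ remains the heaviest edge of $C(e)$. Hence $Y$ is unchanged.

Let $\kappa:(0,\infty)\to(0,\frac12]$ be continuous, and let $K$ be a primitive of $u\mapsto\kappa(e^u)$. The *variation* of a $G$-path $x_0,\dots,x_m$ is $\sum_i|K(u_{x_i})-K(u_{x_{i+1}})|$. Define
$$V_x:=\min\big\{h(x_m)+\text{variation of }(x_0,\dots,x_m)\ :\ m\ge0,\ x_0=x\big\}.$$
Then $-H\le V_x\le h(x)$. We call $x$ *displaced* if $V_x<h(x)$. With $E_x:=r(x)r_\eta\tau_x$, put
$$Z:=\sum_{x\text{ displaced}}\Big[2E_x\big(\cosh(h(x)-V_x)-1\big)-\log\big(1-\kappa(\tau_x)^2\big)\Big]. \tag{3.1}$$

**Lemma 3.1.** *For fixed $G$, consider the maps $\Psi^\pm(u):=u\mp V(u)$ on vectors with distinct coordinates. They preserve the order across every edge of $G$, and they are injective. On each set of a finite measurable partition, they agree with $C^1$ maps whose Jacobians are positive and have product $\prod_{x\text{ displaced}}(1-\kappa(\tau_x)^2)$.*

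*Proof.* If $x$ and $y$ are joined in $G$, then
$$|V_x-V_y|\le|K(u_x)-K(u_y)|\le\tfrac12|u_x-u_y|.$$
This gives the first claim.

Each displaced $x$ has a $G$-neighbor $y$, its *parent*, such that
$$V_x=V_y+|K(u_x)-K(u_y)|>V_y .$$

Suppose that $u$ and $u'$ have the same image and that $V:=V(u)$ differs from $V':=V(u')$. Among the sites with $V_x\ne V'_x$, choose one minimizing $\min(V_x,V'_x)$, and say $V_x<V'_x$. Then $x$ is displaced for $u$. By minimality its parent $y$ satisfies $V_y=V'_y$, and therefore $u_y=u'_y$. It follows that
$$V'_x\le V_y+|K(u'_x)-K(u_y)|\le V_x+\tfrac12|u'_x-u_x|=V_x+\tfrac12(V'_x-V_x),$$
a contradiction. So $V=V'$ and $u=u'$.

Finally, partition according to the displaced sites, their parents, and the signs of $u_x-u_y$ for $y$ the parent of $x$. The parent relation has no cycles, so on each set of the partition $V$ agrees with a triangular $C^1$ map. Its diagonal entries are $\pm\kappa(\tau_x)$ at displaced sites and $0$ elsewhere. ∎

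**Proposition 3.2.** *For every value $y$ of $Y$,*
$$\sqrt{\mathbb P^+(Y=y)\,\mathbb P^-(Y=y)}\ \ge\ \mathbb E\big[e^{-Z/2};\,Y=y\big].$$

*Proof.* Condition on $\omega$, whose law does not depend on the rates. On the set $\{Y=y\}\subset\mathbb R^{\mathcal S}$ the graph $G$ is fixed, and $\Psi^\pm$ maps this set injectively into itself.

The logarithm of an exponential variable of rate $\varrho$ has density $\varrho e^u\exp(-\varrho e^u)$. Put $g_x:=h(x)-V_x$, and let $\mathcal J^\pm$ be the Jacobians. Changing variables gives $\mathbb P^\pm(Y=y)\ge\mathbb E[W^\pm;Y=y]$, where
$$W^\pm:=\mathcal J^\pm\prod_{x\in\mathcal S}\exp\big(\pm g_x-E_x(e^{\pm g_x}-1)\big).$$
In the product $W^+W^-$ the linear terms cancel, and so do all factors from sites that are not displaced. Thus $W^+W^-=e^{-Z}$, and the Cauchy–Schwarz inequality gives the claim. ∎

By Jensen's inequality, this implies (1.1).

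### 3.2. The two statements

**Proposition 3.3 (E1).** *For every $\varepsilon>0$, one can choose $\kappa=\kappa_\eta$ and a constant $Z_0$ so that $\mathbb P(Z>Z_0)\le\varepsilon$ for all small $\eta$.*

For the second statement, let $\varphi$ be conformal in a neighborhood of the closure of a bounded Jordan domain $D$ containing the marked points. Consider two models, each with a sequence of meshes tending to $0$ and with either tie-breaking rule. Model 1 has rate $r_1$ and marked points $\mathbf z$. Model 2 has rate $r_2$ and marked points $\varphi(\mathbf z)$. The rates are admissible, and we assume one of the following:

- $\varphi$ is the identity and $r_1=r_2$;
- $r_1\equiv1$ and $r_2\circ\varphi=|\varphi'|^{-3/4}$ on $D$.

We identify $\varphi(D)$ with $D$ through $\varphi$. A quad is *strictly easier* than a quad $Q$ if it is smaller than $Q$ in the strict order of [SS11]; a slightly shorter and wider copy of $Q$ is an example.

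**Proposition 3.4 (E2).** *Along subsequences, the two models can be coupled so that the following hold almost surely.*

*(i) If a quad in $D$ has a $\lambda$-open crossing in one model for infinitely many indices, then, for every $\varepsilon>0$, each strictly easier quad has a $(\lambda+\varepsilon)$-open crossing in the other model for all large indices. The same holds for closed crossings, with $\lambda-\varepsilon$.*

*(ii) All branches converge as curves, and their limits are simple.*

*(iii) If the limits $\mathcal T^1$ and $\mathcal T^2$ of the two subtrees both lie in $D$, they are equal.*

Taking $\varphi$ to be the identity and $D$ large, and using Lemma 2.1(ii), we see that the limit law $\nu^r_{\mathbf z}$ exists and does not depend on the tie-breaking rule.

### 3.3. Proof of Theorem 1.2

Let $f$ be a function of $\mathcal T_\eta$ with values in $[0,1]$. By Proposition 3.2 and the Cauchy–Schwarz inequality,
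$$\mathbb E[e^{-Z/2}f]\le\sum_yf(y)\sqrt{\mathbb P^+(Y=y)\,\mathbb P^-(Y=y)}\le(\mathbb E^+f)^{1/2}.$$
Since $\mathbb P^+=\mathbb P^{r'}$, (E1) gives
$$\mathbb E^rf\le\varepsilon+e^{Z_0/2}(\mathbb E^{r'}f)^{1/2}.$$
This is the first claim.

For continuous $f$, the inequality passes to the limit. It extends to indicators of Borel sets by approximation in $L^1(\nu^r_{\mathbf z}+\nu^{r'}_{\mathbf z})$. As $\varepsilon$ is arbitrary, $\nu^r_{\mathbf z}\ll\nu^{r'}_{\mathbf z}$. Exchanging $r$ and $r'$ gives the converse. ∎

### 3.4. Proof of Theorem 1.1

(i) Choose Jordan domains $D_0\Subset D_1\Subset D_2\Subset D$ containing the marked points. We show that the image of the restriction of $\nu_{\mathbf z}$ to $\{\mathcal T\subset D_0\}$ is absolutely continuous with respect to $\nu_{\varphi(\mathbf z)}$. This suffices, since we can let $D_0$ increase to $D$ and then apply the same argument to $\varphi^{-1}$.

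*Step 1: shielding the subtree.* Choose a finite family of quads in $D_0$ whose crossings always form a connected set containing a circuit around each marked point. Choose a second finite family, in $D_1\setminus\overline{D_0}$, whose crossings always contain a circuit around $D_0$. We arrange that both properties persist for slightly easier quads.

Let $\mathcal B$ be the event that the first family has $M$-open crossings. Let $\mathcal D$ be the event that the second has $(M+3)$-closed crossings.

On $\mathcal B$, a branch is $M$-open between its first and last visits to the connected set, by (T1). Before and after these visits, it lies inside the circuits around its endpoints. On $\mathcal B\cap\mathcal D$ it therefore cannot meet the closed circuit, and $\mathcal T_\eta\subset D_1$.

*Step 2: the cost of shielding.* Let $f$ be continuous with values in $[0,1]$, and suppose that it vanishes on sets not contained in $D_0$. By (T2), $f(\mathcal T_\eta)\mathbf 1_{\mathcal B}$ is increasing in the labels on which $\mathcal D$ depends, and so is $\mathbf 1_{\mathcal D}$.

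By Theorem B, $\mathcal D$ has probability at least some $c_M>0$. Also, $\mathcal B$ fails with probability at most some $\varepsilon_M$, where $\varepsilon_M\to0$ as $M\to\infty$. The Harris inequality gives, for the rate $1$,
$$\mathbb E f(\mathcal T_\eta)\le\varepsilon_M+c_M^{-1}\,\mathbb E\big[f(\mathcal T_\eta);\mathcal B\cap\mathcal D\big].$$

*Step 3: conclusion.* Let $r$ be admissible with $r\circ\varphi=|\varphi'|^{-3/4}$ on $D_2$, and use the coupling of (E2) in $D_2$. Suppose that $\mathcal B\cap\mathcal D$ occurs infinitely often in model 1. By Proposition 3.4(i), the corresponding events hold in model 2 at the levels $M+1$ and $M+2$. By Step 1, both limiting subtrees then lie in $D_2$, so they are equal. Hence
$$\nu_{\mathbf z}(f)\le\varepsilon_M+c_M^{-1}\int_{\{\mathcal T\subset\varphi(D_2)\}}f(\varphi^{-1}(\mathcal T))\,d\nu^r_{\varphi(\mathbf z)} .$$
As in §3.3, this gives absolute continuity with respect to $\nu^r_{\varphi(\mathbf z)}$. By Theorem 1.2, that law is equivalent to $\nu_{\varphi(\mathbf z)}$.

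(ii) For affine maps, apply (i) with $D=\mathbb C$. Otherwise, $\mathcal T$ almost surely avoids the pole, by Lemma 2.1(iii).

Any two points of $\mathcal T_\eta$ lie on a common branch, and the limiting branches are simple. So $\mathcal T$ is a topological tree and does not separate the plane. It therefore avoids one of a fixed countable family of simple polygonal lines from the pole to infinity. Apply (i) in the complement of each of these lines, and then do the same for $\varphi^{-1}$. ∎

## 4. The cost of the displaced sites: Proof of (E1)

### 4.1. Locality of the graph $G$

**Lemma 4.1.** *If $x$ and $y$ are joined in $G$ and $\tau_x,\tau_y\ge t$, then they lie in one cluster of $\{\lambda\le-t\}$ or in one cluster of $\{\lambda\ge t\}$.*

*Proof.* This is clear for lattice neighbors. Otherwise, say that $x$ is the later endpoint of $e$ and that $y\in C(e)$. If the two labels are negative, all labels on $C(e)$ are at most $\lambda_x\le-t$, and we are done.

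Suppose that they are positive and that the cluster $\mathcal C$ of $y$ in $\{\lambda\ge t\}$ does not contain $x$. Then $x$ is not adjacent to $\mathcal C$. Follow $C(e)$ from $x$ in both directions, and let $v$ and $v'$ be the last sites before $\mathcal C$ is reached.

These two sites lie in the same component of the complement of $\mathcal C$. On the triangular lattice, the sites of such a component that are adjacent to $\mathcal C$ form a connected set, and their labels are smaller than $t$. However, the tree path from $v$ to $v'$ is the arc of $C(e)$ that avoids $e$, and it meets $\mathcal C$. This contradicts (T1). ∎

With $\theta$ as in Lemma 2.1, put $\beta:=\theta/5$ and
$$\ell(t):=\xi(t)^{1-\beta},\qquad\kappa(t):=\min\big(\tfrac12,\,A\,\xi(t)^{1-2\beta}\big),$$
where $A\ge1$ is chosen below. Both functions are nonincreasing, and they decrease by a factor of at most $3$ when $t$ doubles.

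Let $\mathcal G$ be the event that $\mathcal S\subset B_R$ and that, for every $t\ge t_1$, all clusters of $\{\lambda\le-t\}$ and of $\{\lambda\ge t\}$ meeting $B_R$ have diameter at most $\ell(t)$.

By monotonicity, it is enough to check the second condition for dyadic $t\le\eta^{-3/4}$, with $\ell(t)/3$ in place of $\ell(t)$. By Theorem B, it fails at such a $t$ with probability at most $CR^2\xi(t)^{-2}\exp(-c\,\xi(t)^{-\beta})$. Using also Lemma 2.1(ii), we can fix $R$ and then $t_1$ so that $\mathbb P(\mathcal G^c)\le\varepsilon/2$ for small $\eta$.

Increasing $t_1$ if necessary, we also have, for small $\eta$ and every $A\ge1$,
$$H\ell(t)\le\kappa(2t)\log2\qquad\text{for }t\ge t_1. \tag{4.1}$$
Now choose $A$ so that $\kappa=\frac12$ on $(0,e^{4H}t_1]$. In the rest of this section, constants may depend on $r$, $H$, $R$, $t_1$ and $A$.

By Lemma 4.1, on $\mathcal G$,
$$\text{a $G$-connected set whose clocks are all at least $t\ge t_1$ has diameter at most }\ell(t). \tag{4.2}$$

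**Lemma 4.2.** *On $\mathcal G$, every displaced site $x$ satisfies $h(x)-V_x\le C\kappa(\tau_x)$. Moreover, there is a $G$-path from $x$ to a site $y\ne x$ such that every site $v$ of the path satisfies*
$$|u_v-u_x|\le\min\big(4H,\ C|x-y|/\kappa(\tau_x)\big).$$

*Proof.* Take a path realizing $V_x$. Let $y$ be its endpoint and $t$ the smallest clock on it. Both its variation and $h(x)-V_x$ are at most
$$h(x)-h(y)\le\min(H|x-y|,2H).$$

If $t<t_1$, then all clocks on the path are at most $e^{4H}t$, because $\kappa=\frac12$ on $(0,e^{4H}t_1]$ and the variation is at most $2H$. Thus $\kappa=\frac12$ along the path, and both claims follow.

If $t\ge t_1$, then $|x-y|\le\ell(t)$ by (4.2). By (4.1), the variation is at most $K(\log2t)-K(\log t)$, so all clocks on the path lie in $[t,2t]$. On this range $\kappa\ge\kappa(\tau_x)/3$, which gives the second claim. The first follows from $H\ell(t)\le\kappa(2t)\le\kappa(\tau_x)$. ∎

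By (3.1) and Lemma 4.2, on $\mathcal G$,
$$Z\le C\sum_{x\text{ displaced}}(1+E_x)\,\kappa(\tau_x)^2. \tag{4.3}$$

### 4.2. Near ties force four arms

**Lemma 4.3.** *Let $J=(\lambda,\lambda']$ be an interval not containing $0$. Let $\Phi$ be a component of the subgraph of $G$ induced by the sites with labels in $J$. If $\Phi$ has diameter at least $\rho\ge\eta$, then it is $(\rho/4)$-essential for the levels $(\lambda,\lambda)$.*

*Proof.* Consider an annulus as in the definition, disjoint from $\Phi$. There are points of $\Phi$ on both sides of it, so it separates two sites $x,y\in\Phi$ that are joined in $G$. They are not lattice neighbors. We may therefore assume that $x$ is the later endpoint of an edge $e\notin T$ and that $y\in C(e)$.

Every site of $C(e)$ has label at most $\lambda_x$. The sites of $C(e)$ with labels in $J$ are joined to $x$ in $G$, so they belong to $\Phi$. Hence the two arcs of $C(e)$ between $x$ and $y$ cross the annulus along $\lambda$-open paths.

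The tree path between these two crossings passes through $y$, which is $\lambda$-closed. By (T1), the crossings lie in distinct $\lambda$-open clusters. ∎

### 4.3. Summation over the scales

*Proof of Proposition 3.3.* By Markov's inequality, it suffices to bound $\mathbb E[Z;\mathcal G]$ uniformly in $\eta$. We use (4.3), together with the following consequence of Lemma 2.1(iii), valid for $\ell\ge\eta$:
$$\sum_{x\in B_R}\eta^2\,\mathbb P(N(x,\ell))\le C\ell^\theta. \tag{4.4}$$

*Step 1: the lattice scale.* If $\tau_x\ge\eta^{-3/4}$, then $\kappa(\tau_x)\le A\eta^{1-2\beta}$. The variable $E_x$ has mean $1$ and is independent of $\mathcal S$. By (4.4), the expected contribution of all such sites of $\mathcal S\cap B_R$ is at most
$$C\eta^{-2+\theta}\,\eta^{2-4\beta}=C\eta^{\beta}.$$
For the other sites, $E_x\le C$.

*Step 2: one scale of labels.* Fix a dyadic $t\le\eta^{-3/4}$ and a site $x\in B_R$. Suppose that $\mathcal G$ holds and that $x$ is displaced, with $\tau_x\in[t,2t)$. Let $y$ be as in Lemma 4.2, and let $\rho\in\eta2^{\mathbb N}$ satisfy $\rho\le|x-y|<2\rho$. Put
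$$w:=\min\big(4H,\,C\rho/\kappa(t)\big).$$

The labels of the path from $x$ to $y$ all lie in one interval $J$ of a deterministic family, depending on $t$ and $\rho$, of at most $C/w$ intervals. These intervals have length at most $Cwt$, and their endpoints are comparable to $\pm t$. A given label lies in $J$ with probability at most $p:=Cwt\eta^{3/4}$.

Let $\Phi$ be the component of $x$ for $J$. Its diameter lies in $[\rho',2\rho')$ for some dyadic $\rho'\ge\rho$. By (4.2) and the inclusion $\mathcal S\subset B_R$, this diameter is at most
$$\bar\ell:=\min(C\ell(t),2R).$$

We apply Lemma 2.2(ii) with radius $\rho'/4$, using (2.1) and Lemma 4.3. Its parameter satisfies $a\le Cwt(\rho')^{3/4}$. This is bounded for $t\le1$. For $t\ge1$ we have $t=\xi(t)^{-3/4}$ and $w\le C\xi(t)^\beta$, so that $a\le C\xi(t)^{\beta/4}\le C$.

The sum over the sizes $j\ge2$ is therefore at most a constant times the bound for $j=2$. So a suitable essential set exists with probability at most
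$$Cp\,(\eta/\rho')^{5/4}\cdot p\,(\rho'/\eta)^{3/4}\le Cw^2t^2\eta^2(\rho')^{-1/2}.$$
This event depends only on the labels in $B(x,2\bar\ell)$. It is independent of $N(x,2\bar\ell)$, which occurs because $x\in\mathcal S$.

Summing over $\rho'\ge\rho$ and over the intervals $J$ gives
$$Cwt^2\eta^2\rho^{-1/2}\le Ct^2\eta^2\rho^{1/2}/\kappa(t).$$
Summing next over $\rho\le\bar\ell$, we obtain
$$\mathbb P\big(\mathcal G,\ x\text{ is displaced},\ \tau_x\in[t,2t)\big)\le C\eta^2\,\frac{t^2\,\bar\ell^{\,1/2}}{\kappa(t)}\,\mathbb P(N(x,2\bar\ell)).$$

*Step 3: the sum over scales.* By (4.3) and (4.4), the scale $t$ contributes at most
$$C\kappa(t)\,t^2\,\bar\ell^{\,1/2+\theta}$$
to $\mathbb E[Z;\mathcal G]$. For $t\le1$, this is at most $Ct^2$. For $t\ge1$, it is at most a constant times $\xi(t)$ raised to the power
$$(1-2\beta)-\tfrac32+(1-\beta)\big(\tfrac12+\theta\big)=\theta-\big(\tfrac52+\theta\big)\beta\ \ge\ \tfrac\theta4 .$$
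Both bounds are summable over dyadic $t$. ∎

With $\theta=\beta=0$, the last exponent would vanish. This is the bulk logarithm of §1.4, and the thinness of $\mathcal S$ is what removes it.

## 5. Conformal covariance of the subtrees: Proof of (E2)

It suffices to treat one branch $\gamma$, with endpoints $a$ and $b$. The arguments of this section use the tree only through (T1), so they apply to both tie-breaking rules.

### 5.1. Regularity of a branch

**Lemma 5.1.** *Fix $M,M',R\ge1$ and $\rho>0$. Each of the following has probability tending to $1$ when $\eta\to0$ and then $\varepsilon\to0$.*

*(a) Let $\mathcal I$ be the set of sites $x\in B_R$ with labels in $(-M,M']$ such that $A(x;\eta,\rho)$ has four $(-M,M')$-arms. The sites of $\mathcal I$ are at least $\varepsilon$ apart. Their labels are at least $\varepsilon$ apart and exceed $-M+\varepsilon$.*

*(b) No annulus $A(z;\varepsilon,\rho)$ with $z\in B_R$ has six $(-M,M')$-arms.*

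*(c) The sites of $\gamma$ at distance at least $\rho$ from $\{a,b\}$ have labels at most $1/\varepsilon$. Those among them that are $(-M)$-closed are at least $\varepsilon$ apart.*

*(d) For some dyadic $s\in(\varepsilon,\rho)$, the annuli $A(a;s,2s)$ and $A(a;4s,8s)$ contain $(-M)$-open circuits that belong to one cluster. These are produced by the crossings of a fixed family of rectangles, scaled by $s$. The same holds around $b$.*

*Proof.* (a) By Theorem A, $\mathbb E|\mathcal I|\le C$. Any two sites of $\mathcal I$ form a $\rho$-essential set. By Lemma 2.2(i), the expected number of pairs at distance less than $\varepsilon$ is at most $C\varepsilon^{3/4}$.

The set $\mathcal I$ depends only on which labels lie below, in, or above $(-M,M']$. Given this information, the labels on $\mathcal I$ are independent and have bounded densities. This gives the remaining claims.

(b) By Theorem A and a union bound over $C\varepsilon^{-2}$ disks, the probability of failure is at most $C\varepsilon^{1/2}$.

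(d) This follows from RSW in disjoint annuli.

(c) By Theorem B, for large $M''$ there is, with high probability, a connected $M''$-open set containing circuits around $a$ and $b$ within distance $\rho/2$ of these points. By (T1), all sites of $\gamma$ at distance at least $\rho/2$ from $\{a,b\}$ are then $M''$-open. This gives the first claim. By Lemma 2.1, we may also assume that $\gamma$ lies in a fixed disk.

Let $\Phi$ be the set of these sites that are $(-M)$-closed. Consider an annulus centered at $x\in\Phi$ that is disjoint from $\Phi$ and whose outer disk stays at distance at least $\rho/2$ from $\{a,b\}$. The branch crosses it before and after $x$, along $(-M)$-open paths. By (T1), the two crossings lie in distinct $(-M)$-open clusters, so the annulus has four $(-M,-M)$-arms.

Call a dyadic $s\ge\eta$ *crowded* if there is an $(s/4)$-essential set of diameter at most $3s$, meeting the fixed disk, that consists of between three and six sites with labels in $(-M,M'']$. By Lemma 2.2(ii), this has probability at most
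$$Cs^{-5/4}(s^{3/4})^2=Cs^{1/4}.$$
Fix a small dyadic $s_0<\rho/100$. With high probability, no $s\le s_0$ is crowded.

An *$s$-component* is a component of the graph on $\Phi$ that joins sites at distance at most $s$. We claim that, for dyadic $s\le s_0$, every $s$-component containing a site at distance at least $\rho/2+10s$ from $\{a,b\}$ has at most two sites. This is trivial for $s<\eta$.

Assume the claim at $s/2$ and suppose that it fails at $s$. Choose three sites that are connected at scale $s$ and include the given one. By the induction hypothesis, the union of their $(s/2)$-components has between three and six sites. It has diameter at most $3s$ and lies at distance more than $s/2$ from the rest of $\Phi$. Hence it is $(s/4)$-essential, and $s$ is crowded. This proves the claim.

Thus, for $\varepsilon<s_0$, two sites as in (c) at distance less than $\varepsilon$ form a whole $s_0$-component. This pair is $(s_0/2)$-essential. By Lemma 2.2(i), such a pair exists with probability at most $Cs_0^{-5/4}\varepsilon^{3/4}$. ∎

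### 5.2. Identification of the limits

*Proof of Proposition 3.4.* Let $\Delta_M$ be the largest diameter of a $(-M)$-open cluster meeting a given bounded region. By Theorem B, $\Delta_M\to0$ in probability as $M\to\infty$, uniformly for small $\eta$.

*Step 1: the coupling.* Cut $\gamma$ at its $(-M)$-closed sites at distance at least $\rho$ from $\{a,b\}$. By Lemma 5.1(c), this gives a tight number of pieces. Each has diameter at most $2\rho+2\Delta_M+O(\eta)$. So the branches are tight as curves, by the compactness criterion of [AB99].

For each model, pass to a subsequence along which the following converge jointly in law:

- the percolation process in $D$;
- the branches;
- the variables $\Delta_M$;
- the optimal values of $\varepsilon$ in Lemma 5.1, for a countable cofinal family of parameters.

By Theorem C, the two limiting percolation processes have the same law. Glue the two joint limit laws along this common marginal, and use the Skorokhod representation theorem.

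Almost surely, each conclusion of Lemma 5.1 then holds in both models, with some random $\varepsilon>0$, for all large indices. From now on we argue with a fixed outcome, and we pass to further subsequences freely.

In the quad-crossing topology, a quad that is crossed infinitely often is crossed in the limit. If it is crossed in the limit, every strictly easier quad is eventually crossed. Using continuity levels of the limiting process between $\lambda$ and $\lambda+\varepsilon$, we obtain (i) for open crossings. The statement for closed crossings follows by duality.

*Step 2: the limiting branches are simple.* Suppose that a limiting branch passes twice through $z\notin\{a,b\}$, with a nontrivial loop in between. Take $M$ so large that $\Delta_M$ is eventually smaller than half the diameter of this loop.

By (c), each passage gives two $(-M)$-open arms from a vanishing neighborhood of $z$ to a fixed distance. By (T1), the arms of different passages lie in distinct clusters, so two closed arms separate them. These six arms contradict (b).

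A return to $a$ or $b$ is excluded by (d), since a tree path stays in a $(-M)$-open cluster between two visits to it. This proves (ii).

*Step 3: the marks.* Assume that both limiting branches $\gamma^1$ and $\gamma^2$ lie in $D$, and fix a large $M$. Apply (d) in model 1 at the level $-M-1$ and with a small radius. By (i), both models then have $(-M)$-open clusters $\mathcal C^i_a$ and $\mathcal C^i_b$, for $i=1,2$. Each contains an inner and an outer circuit around $a$ or $b$, and both inner circuits lie inside both outer circuits.

The *marks* of model $i$ are the $(-M)$-closed sites of its branch between $\mathcal C^i_a$ and $\mathcal C^i_b$. They lie outside the outer circuits. By (c), they are uniformly separated, and their labels are at most $M'-1$ for some $M'$.

By (T1), the two neighbors of a mark on the branch lie in distinct $(-M)$-open clusters, whose diameters are bounded below. So the marks belong to the set $\mathcal I$ of (a) for some $\rho>0$. We take $\rho$ smaller than the radii of the inner circuits.

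Along a subsequence, the sets $\mathcal I$ of the two models converge to finite sets of pairs (position, label). Within each set, the positions are distinct, and the labels are distinct and larger than $-M$. The marks converge to subsets $F^1$ and $F^2$ of these sets.

We will show that $F^1=F^2$. The curve $\gamma^i$ contains $a$, $b$ and the positions in $F^i$, and it stays within distance $O(\lim\Delta_M)$ of these points. Letting $M\to\infty$ then gives (iii).

*Step 4: following $\gamma^2$ in model 1.* Write $F^2=\{(y_j,\mu_j)\}$, and fix small $\delta,\varepsilon>0$. Consider the limit of the part of the second branch between its two inner circuits. Cover it by consecutive overlapping arcs of two kinds:

- an arc in $B(y_j,\delta/2)$ having $y_j$ in its interior, for each $j$;
- arcs containing no $y_j$.

In model 2, these arcs are limits of paths that are $(\mu_j+\varepsilon/2)$-open and $(-M)$-open, respectively.

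The arcs are simple, so we may apply (i) to thin quads around them. In model 1, this gives paths that stay arbitrarily close to the arcs and run from near one end to near the other. They are $(\mu_j+\varepsilon)$-open and $(-M+\varepsilon)$-open, respectively.

Two consecutive paths pass close to a common interior point of their arcs, and both continue to a fixed distance in both directions. If they were not connected near that point by a $(\mu_j+\varepsilon)$-open path, there would be six $(-M,M')$-arms, contradicting (b). Also, the first and last paths cross the outer circuits of model 1.

Hence $\mathcal C^1_a$ and $\mathcal C^1_b$ are joined by a path whose labels are at most $\mu_j+\varepsilon$ in each $B(y_j,\delta)$, and at most $-M+\varepsilon$ elsewhere.

Let $\Phi$ be a minimal set of $(-M)$-closed sites of this path that joins the two clusters when added to the $(-M)$-open sites. Each site of $\Phi$ is pivotal for this connection, so it belongs to $\mathcal I$. The limit of $\mathcal I$ is finite. For $\delta$ and $\varepsilon$ small enough, we conclude that
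$$\text{each site of $\Phi$ has limiting position $y_j$ and limiting label at most $\mu_j$, for some $j$.} \tag{5.1}$$

*Step 5: the highest unmatched mark.* Suppose that $F^1\ne F^2$, and let $(y,\mu)$ have the largest label in their symmetric difference. Step 4 also holds with the models exchanged, so we may assume that $(y,\mu)\in F^1\setminus F^2$. Let $f$ be the corresponding mark of model 1.

Consider a site of $\Phi$, and let $j$ be given by (5.1).

- If $\mu_j>\mu$, then $(y_j,\mu_j)\in F^1$. Since the positions in $\mathcal I$ are distinct, the site is a mark other than $f$.
- If $\mu_j\le\mu$, its limiting label is at most $\mu$. Equality would make it $f$, and would give $(y,\mu)=(y_j,\mu_j)\in F^2$. So its label is eventually smaller than $\lambda_f$.

Let $\omega'$ be the set of sites of model 1 with labels smaller than $\lambda_f$, and call a mark *high* if its label exceeds $\lambda_f$. We have found a simple path from $\mathcal C^1_a$ to $\mathcal C^1_b$ that consists of sites of $\omega'$ and high marks. The marks are separated, so every cluster of $\omega'$ used by this path has diameter bounded below.

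By (T1), the two neighbors of a high mark on the branch lie in distinct clusters of $\omega'$. These clusters also have diameters bounded below. By (b), no third such cluster is adjacent to the mark. The path therefore enters and leaves a high mark through clusters that meet the branch on the same side of $f$.

By (T1) again, no cluster of $\omega'$ meets the branch on both sides of $f$. So the path only visits clusters on the side of $a$, and it cannot reach $\mathcal C^1_b$. This contradiction shows that $F^1=F^2$. ∎

## Appendix A. The multipoint bound: Proof of Lemma 2.2

Bounds of this type for one-arm events appear in [Kis14].

(i) Call a pair $(i,s)$, with $s\in\eta2^{\mathbb N}$, *relevant* if $8s<d_i$. Call it *isolated* if, in addition, no point of $\Phi$ lies at a distance in $(s/2,8s]$ from $x_i$.

For isolated pairs, the annuli $A(x_i;s,2s)$ are disjoint from $\Phi$ and from each other. Indeed, take isolated pairs $(i,s)$ and $(l,s')$ with $l\ne i$ and $s'\le s$. Either $|x_i-x_l|>8s$, and the two outer disks are disjoint. Or $8s'<|x_i-x_l|\le s/2$, and then $B(x_l,2s')\subset B(x_i,s)$.

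Next we count the relevant pairs that are not isolated. Let $\mathcal M$ be a Euclidean minimal spanning tree of $\Phi$. For such a pair $(i,s)$, the tree $\mathcal M$ contains a path from $x_i$ that exits $B(x_i,s/2)$ and uses only edges of length at most $8s$. For fixed $s$, these disks are disjoint. So the number of such pairs is at most
$$\sum_s\frac2s\sum_{e\in\mathcal M:\ |e|\le8s}|e|\ \le\ 32j .$$

For each $i$, merge the annuli of consecutive isolated pairs. This gives at most $33j$ disjoint annuli, all disjoint from $\Phi$. If $\Phi$ is essential, each has four arms, and these events are independent. In total, at most $Cj$ dyadic scales between $\eta$ and the radii $d_i$ are left uncovered. Multiplying the four-arm bounds proves (i).

(ii) Given $x_1=x,x_2,\dots,x_{i-1}$, the number of sites $x_i\in B(x,12\rho)$ with $d_i\asymp s$ is at most $C\eta^{-2}\min(is^2,\rho^2)$. Summing over dyadic $s\le\rho$ gives
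$$\sum_{x_i}(\eta/d_i)^{5/4}\le C\,i^{5/8}(\rho/\eta)^{3/4}.$$
Now sum the bound of (i) over $x_j,\dots,x_2$ in turn, and divide by the $(j-1)!$ orderings. The labels on $\Phi$ are independent of the event that $\Phi$ is essential, and they contribute a factor of at most $p^j$. ∎
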